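\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\bx}{\mathsf{box}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\supp}{supp}

\title{Polynomial Bounds for Restricted $3$-Arithmetic Progressions in $\mathbb{F}_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, and let $A\subseteq\F_p^n$ contain no progression $x,x+a,x+2a$ with $a\in\{0,1\}^n\setminus\{0\}$. We prove that $A$ has density at most $Cn^{-c}$, where $c,C>0$ depend only on $p$. The previous bound was $C(\log\log\log n)^{-c}$, and for $p\geq 5$ this was also the best bound for differences in $\{0,1,2\}^n$. Along the way we prove an inverse theorem with polynomial bounds for $3$-wise correlations over any pairwise connected distribution.
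\end{abstract}

\section{Introduction}
Roth~\cite{Roth} proved that every set of integers of positive density contains a three-term arithmetic progression. The right quantitative form of this statement has been pursued ever since, and the work of Kelley and Meka~\cite{KM} gives quasi-polynomial bounds. In the finite field model more is known. Meshulam~\cite{Meshulam} showed by Fourier analysis that a progression-free subset of $\F_p^n$ has density $O(1/n)$, and the polynomial method~\cite{CLP,EG} shows that its density is exponentially small.

Both arguments run into difficulty when the common difference must lie in $S^n$ for a small set $S\subseteq\F_p$ containing $0$. The hardest case is $S=\{0,1\}$. We call a triple $x,x+a,x+2a$ with $a\in\{0,1\}^n\setminus\{0\}$ a \emph{restricted $3$-AP}. These patterns were considered by H\k{a}z\l{}a, Holenstein and Mossel~\cite{HHM}, and Green~\cite{Green} asked how large a set avoiding them can be. The density Hales--Jewett theorem~\cite{Polymath} shows that its density tends to $0$, at a very slow rate.

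Bhangale, Khot and Minzer~\cite{BKM} obtained the bound $O((\log\log\log n)^{-c})$ for $S=\{0,1,2\}$. Bhangale, Khot, Liu and Minzer~\cite[Theorem 3]{BKLM} then proved the same bound for $S=\{0,1\}$. Conlon, Fox and Pham~\cite{CFP} extended the polynomial method to all $S$ with $|S|>(p+1)/2$. That range never includes $\{0,1\}$, and it includes $\{0,1,2\}$ only for $p=3$. Other recent work treats counting versions~\cite{BKLMcount,Hitting} and polynomial progressions~\cite{BFKLS}. To our knowledge, the triple logarithmic bound has remained the best one whenever $2\leq |S|\leq (p+1)/2$.

\subsection{Main Results}
We remove all three logarithms, for the smallest set of differences.

\begin{thm}\label{thm:main}
For every odd prime $p$ there are $c,C>0$ such that every $A\subseteq\F_p^n$ with no restricted $3$-AP satisfies
\[
|A|\leq Cn^{-c}p^n.
\]
\end{thm}

After a dilation, the same bound applies to differences in $S^n$ for any $S\subseteq \F_p$ with $0\in S$ and $|S|\geq2$. In particular it applies in the setting of~\cite{BKM}.

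The proof relies on a new inverse theorem. A distribution on a product $\Sigma_1\times\Sigma_2\times\Sigma_3$ of finite alphabets is \emph{pairwise connected} if, for all $i\neq j$, the support of its marginal on $\Sigma_i\times\Sigma_j$ is a connected bipartite graph on $\Sigma_i\sqcup\Sigma_j$. A \emph{product function} is a function $P(x)=\prod_iP_i(x_i)$ in which every $P_i$ takes values of modulus $1$.

\begin{thm}\label{thm:inverse}
For every pairwise connected distribution $\mu$ there is $C>0$ such that the following holds for all $n$ and all $0<\eps\leq1/2$. Suppose that $f,g,h$ are $1$-bounded complex functions with
\[
\bigl|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\bigr|\geq\eps.
\]
Then there are a product function $P$ and a function $L$ of degree at most $\eps^{-C}$, with $\norm{L}_2\leq1$, such that $|\inner{f}{PL}|\geq\eps^{C}$.
\end{thm}

This statement was proved in~\cite[Theorem 1]{BKLM} with degree $\exp(\eps^{-O(1)})$ and correlation $\exp(-\exp(\eps^{-O(1)}))$. That paper raises the possibility of a polynomial correlation, which Theorem~\ref{thm:inverse} confirms.

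\begin{remark}
We comment on the scope of Theorem~\ref{thm:main}.
\begin{enumerate}
\item Green suggests that the true bound may be $(p-\eps)^n$ (see~\cite{CFP}). We neither prove nor disprove this. Our argument needs $c$ to be small, and gives no superpolynomial decay.
\item For $p=3$ and $\omega=e^{2\pi\sqrt{-1}/3}$, the map $x\mapsto\sum_i3^i\omega^{x_i}$ sends restricted $3$-APs to non-degenerate equilateral triangles in $\mathbb{Z}[\omega]$. By averaging over translates, an exponential bound would give a power saving for subsets of a lattice disc of radius $N$ with no equilateral triangle. Theorem~\ref{thm:main} corresponds there to density $(\log N)^{-c}$.
\item The field structure plays no role. The same proof applies to any pairwise connected, translation invariant pattern in $G^3$ that contains the diagonal, where $G$ is a non-trivial finite Abelian group.
\end{enumerate}
\end{remark}

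\subsection{Our Techniques}
\subsubsection{The Inverse Theorem}
We begin, as in~\cite{BKM4,BKLM}, with the ``path trick''. It shows that a random restriction of $f$ has a large box norm across a random bipartition of its coordinates. The averaged box norm is the swap norm of~\cite{BKLM}, and it also underlies the product test of Harrow and Montanaro~\cite{HM}. From this point our argument is different.

We first remove the restriction by H\"older's inequality. We then contract two copies of $f$ against the same random vector on a sparse set of coordinates. What remains has low degree relative to some product vector, in the spirit of the conditioning arguments of Brand\~ao and Harrow~\cite{BH}. A Cauchy--Schwarz argument transfers this structure to $f$ itself, outside a sparse exceptional set. Finally, two conclusions with disjoint exceptional sets combine into one with none. There is no iteration, so all losses are polynomial.

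\subsubsection{From the Inverse Theorem to Restricted $3$-APs}
As in~\cite{BKM}, we look for density increments on affine subspaces whose directions are indicators of disjoint blocks. Even with Theorem~\ref{thm:inverse}, two issues stand in the way of a polynomial bound.
\begin{enumerate}
\item We must make product functions nearly constant on such subspaces. Their values need not be roots of unity, and we cannot afford to lose even a factor $\log n$ in the dimension at each step.
\item An increment from a single product function is too small. A factor $M$ lost in the dimension must buy a factor $M^c$ in the density.
\end{enumerate}

\paragraph{The first issue.}
Given $R$ product functions, we find $p$ disjoint sets of size $O(R)$ on which they look almost identical, and give these sets the values $0,1,\ldots,p-1$. Adding a constant only permutes the values, as in K\v{r}\'{\i}\v{z}'s work in Euclidean Ramsey theory~\cite{Kriz}. We draw the sets from a spread family, as in~\cite{ALWZ}, so that creating a block hardly changes the average of a given function. The minimax theorem then gives an almost uniform cover by good subspaces, and the dimension drops only by a factor polynomial in $R$.

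\paragraph{The second issue.}
We pass to a subspace on which no increment of the required size exists. There we show that, for each accuracy $\delta$ down to a small power of $1/n$, the normalized indicator of $A$ has a model bounded by $\delta^{-O(c)}$. The models come from the duality proof of the dense model theorem~\cite{Gowers,RTTV}. Their size grows much more slowly than their accuracy improves, so their progression counts form a convergent telescoping sum. The coarsest model is nearly constant, and this gives the count. Balancing the size of an increment against its cost goes back to Heath-Brown~\cite{HB} and Szemer\'edi~\cite{Sz}.

\section{Preliminaries}
We write $I\subseteq_t[n]$ for a random set containing each element independently with probability $t$, and $\overline I=[n]\setminus I$. Norms and inner products of functions are taken with respect to the underlying probability measure. We use von Neumann's minimax theorem for functions that are affine in each of two variables ranging over finite-dimensional compact convex sets.

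\subsection{The Efron--Stein Decomposition}
Every function on a finite product probability space has an orthogonal decomposition $f=\sum_{S\subseteq[n]}f^{=S}$, where
\begin{equation}\label{eq:ES}
f^{=S}=\sum_{T\subseteq S}(-1)^{|S\setminus T|}\,\E[f\mid x_T],
\qquad
\E[f\mid x_I]=\sum_{S\subseteq I}f^{=S};
\end{equation}
see~\cite[Chapter 8]{OD}. The degree of $f$ is the largest $|S|$ with $f^{=S}\neq0$. Its influences are $\Inf_i[f]=\sum_{S\ni i}\norm{f^{=S}}_2^2$. By orthogonality,
\begin{equation}\label{eq:inf}
\sum_i\Inf_i[f]\leq\deg(f)\norm{f}_2^2,
\qquad
\bigl\|f-\E[f\mid x_{\overline U}]\bigr\|_2^2\leq\sum_{i\in U}\Inf_i[f].
\end{equation}

\subsection{Degree Relative to a Product Vector}
Let $\Sigma$ be a finite probability space, and let $\phi=(\phi_i)_{i\in I}$ be unit vectors in $L_2(\Sigma)$. Let $N_i^\phi$ be the orthogonal projection onto $\phi_i^\perp$, acting on the $i$th variable. These projections commute, so $N^\phi=\sum_{i\in I}N_i^\phi$ has non-negative integer eigenvalues. Let $\Gamma_d^\phi$ be the orthogonal projection onto its eigenspaces with eigenvalue at most $d$. Then
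\begin{equation}\label{eq:markov}
\norm{v-\Gamma_d^\phi v}_2^2\leq\inner{N^\phi v}{v}/d.
\end{equation}
If $I=[n]$ and the $\phi_i$ are the factors of a product function $P$, we write $N_i^P$ and $\Gamma_d^P$. The image of $\Gamma_d^P$ is $\{PL:\deg L\leq d\}$.

\subsection{Block Subspaces}
\begin{definition}
A \emph{block subspace} of $\F_p^n$ of dimension $m\geq1$ is a set
\[
W=\Bigl\{z+\sum_{j=1}^my_j1_{I_j}:y\in\F_p^m\Bigr\},
\]
where $z\in\F_p^n$ and the \emph{blocks} $I_1,\ldots,I_m\subseteq[n]$ are disjoint and non-empty.
\end{definition}
These are the sets produced by the specialized changes of basis of~\cite{BKM}. The next fact holds because the blocks are disjoint.

\begin{fact}\label{fact:block}
The map $y\mapsto z+\sum_jy_j1_{I_j}$ sends restricted $3$-APs to restricted $3$-APs. It sends block subspaces of $\F_p^m$ to block subspaces of $\F_p^n$ of the same dimension.
\end{fact}

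\section{The Inverse Theorem}
In this section $\mu$ is pairwise connected, $\Sigma=\Sigma_1$ carries the first marginal $\mu_1$, and implied constants depend only on $\mu$. For $f\colon\Sigma^n\to\mathbb{C}$, define
\[
\bx_I(f)=\E_{a,a'\in\Sigma^I}\Bigl|\E_{b\in\Sigma^{\overline I}}\,f(a,b)\overline{f(a',b)}\Bigr|^2,
\qquad
\bx_t(f)=\E_{I\subseteq_t[n]}\,\bx_I(f).
\]
Two applications of Cauchy--Schwarz show that, for $1$-bounded $u$ and $v$,
\begin{equation}\label{eq:boxCS}
\bigl|\E_{a,b}\,f(a,b)u(a)v(b)\bigr|^4\leq\bx_I(f).
\end{equation}

\subsection{From Correlations to Box Norms}
The next lemma is the path trick of~\cite{BKM4,BKLM}. We include its short proof.

\begin{lemma}\label{lem:path}
Let $\nu$ be a distribution on a finite set $X\times Y\times Z$ whose bipartite graph on $X\sqcup Y$ is connected. There are an odd integer $r$ and a distribution $\nu'$ on $X\times Y\times Z^r$, with the same marginal on $X$, such that:
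\begin{enumerate}
\item every pair in $X\times Y$ has positive probability under $\nu'$;
\item if $(x,y,z)\in\supp\nu$, then $(x,y,(z,\ldots,z))\in\supp\nu'$;
\item for all $n$ and all $1$-bounded $f,g,h$, there are $1$-bounded $g',h'$ with
\[
|\E_{\nu'^{\otimes n}}[fg'h']|\geq|\E_{\nu^{\otimes n}}[fgh]|^{r+1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Sample $x$ from its marginal and walk for $r=2k+1$ steps in the bipartite graph. In each step, sample a triple from $\nu$ conditioned on the current vertex, record its third entry, and move to its other vertex. Let $\nu'$ be the law of the initial vertex, the final vertex and the record $(z_1,\ldots,z_r)$. The walk may go back and forth along one edge. This gives the second item, and together with connectivity it gives the first item for large $r$.

Define $Tu(x)=\E_{\nu^{\otimes n}}[u(y)h(z)\mid x]$. Then $g'=T^*\overline f$ is $1$-bounded, and $|\E[fgh]|=|\inner{g}{g'}|\leq\norm{g'}_2$. With $h'=h(z_1)\overline{h(z_2)}\cdots h(z_r)$ we have
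\[
\E_{\nu'^{\otimes n}}[fg'h']
=\inner{(TT^*)^{k+1}\overline f}{\overline f}
\geq\inner{TT^*\overline f}{\overline f}^{k+1}
=\norm{g'}_2^{r+1}.
\]
The inequality follows from the spectral theorem and Jensen's inequality, since $\norm f_2\leq1$.
\end{proof}

\begin{lemma}\label{lem:box}
There are $0<\beta<1/2$ and $C>0$, depending only on $\mu$, such that all $1$-bounded $f,g,h$ satisfy $\bx_\beta(f)\geq|\E_{\mu^{\otimes n}}[fgh]|^C$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:path} to $\mu$, and discard the letters of probability zero from the new third alphabet. The graph between the first and third alphabets is still connected, by the second item. So we may apply the lemma again with the roles of the second and third alphabets exchanged. We obtain a distribution $\nu$ with first marginal $\mu_1$, and $1$-bounded $g',h'$ with
\[
|\E_{\nu^{\otimes n}}[fg'h']|\geq|\E_{\mu^{\otimes n}}[fgh]|^{O(1)}.
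\]
Fix a letter $z^*$ of the third alphabet of $\nu$ and a constant tuple $y^*$ in its second alphabet. By the first two items, each $x\in\Sigma$ occurs in $\supp\nu$ together with $y^*$, and also together with $z^*$. Hence, for a small $\beta>0$,
\[
\nu=\beta\nu_1+\beta\nu_2+(1-2\beta)\nu_3,
\]
where all three distributions have first marginal $\mu_1$. Under $\nu_1$ the second entry is $y^*$ and the third is a function of the first. Under $\nu_2$ the third entry is $z^*$ and the second is a function of the first.

For $0\leq\tau\leq1-\beta$, put each coordinate independently in $I$, $J$ or $K$ with probabilities $\beta$, $1-\beta-\tau$ and $\tau$. Let $\Psi(\tau)$ be the expected value of $\bx_I$ of the function obtained from $f$ by fixing $x_K\sim\mu_1^K$. Thus $\Psi(0)=\bx_\beta(f)$ and $\Psi(1-\beta)\leq1$.

Now take $\tau=1-2\beta$, and sample from $\nu^{\otimes n}$ by using $\nu_1,\nu_2,\nu_3$ on $I,J,K$ respectively. Once the partition and the triples on $K$ are fixed, $g'$ depends only on $x_J$ and $h'$ only on $x_I$. By~\eqref{eq:boxCS} and Jensen's inequality,
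\[
|\E_{\nu^{\otimes n}}[fg'h']|^4\leq\Psi(1-2\beta).
\]

It remains to compare $\Psi(1-2\beta)$ with $\Psi(0)$. Consider the following Hermitian forms on $\mathbb{C}^{\Sigma\times\Sigma}$:
\[
q_1(G)=\E_{u,v}|G(u,v)|^2,\qquad q_2(G)=|\E_uG(u,u)|^2,\qquad q_3(G)=\E_u|G(u,u)|^2.
\]
They describe a coordinate in $I$, $J$ and $K$ respectively. Therefore
\[
\Psi(\tau)=(q+\tau q')^{\otimes n}(f\otimes\overline f),
\qquad\text{where}\quad q=\beta q_1+(1-\beta)q_2,\quad q'=q_3-q_2.
\]
The form $q$ is positive definite and $q'$ is positive semidefinite. Choose a basis that is orthonormal for $q$ and diagonalizes $q'$, with eigenvalues $\lambda_s\geq0$. Expanding $f\otimes\overline f$ in the tensor power of this basis gives
\[
\Psi(\tau)=\sum_{s_1,\ldots,s_n}c_{s_1,\ldots,s_n}\prod_{i=1}^n(1+\tau\lambda_{s_i}),
\]
with non-negative coefficients that do not depend on $\tau$. There is $\theta=\theta(\mu)\in(0,1)$ such that $1+(1-2\beta)\lambda_s\leq(1+(1-\beta)\lambda_s)^{1-\theta}$ for each of the $|\Sigma|^2$ eigenvalues. H\"older's inequality now gives
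\[
\Psi(1-2\beta)\leq\Psi(0)^\theta\,\Psi(1-\beta)^{1-\theta}\leq\bx_\beta(f)^\theta.\qedhere
\]
\end{proof}

\subsection{From Box Norms to Product Vectors}
Fix $f$ with $\norm f_2\leq1$. For $I\subseteq[n]$, let $\rho_I=\rho_I[f]$ be the operator on $L_2(\Sigma^I)$ given by
\[
\rho_Iu=\E_{b\in\Sigma^{\overline I}}\,\inner{u}{f(\cdot,b)}\,f(\cdot,b).
\]
It is positive semidefinite, and $\Tr(X\rho_I)=\inner{Xf}{f}$ for every operator $X$ on $L_2(\Sigma^I)$. In particular its trace and its operator norm are at most $1$. Here and below, an operator on $L_2(\Sigma^I)$ acts on functions of more variables through the variables in $I$.

On $L_2(\Sigma^n\times\Sigma^n)$, let $S_i$ exchange the $i$th coordinates of the two arguments. The operators $\Pi_i=(1+S_i)/2$ are commuting orthogonal projections. Put $S_I=\prod_{i\in I}S_i$ and $\Pi_I=\prod_{i\in I}\Pi_i$. Expanding the definitions gives
\begin{equation}\label{eq:rho}
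\rho_If=\rho_{\overline I}f,\qquad
\inner{\rho_Iu}{u}=\inner{S_I(u\otimes f)}{u\otimes f},\qquad
\inner{\rho_If}{f}=\Tr(\rho_I^2)=\bx_I(f).
\end{equation}
Since $1-t+tS_i=1-2t+2t\Pi_i$, it follows that for $t\leq1/2$,
\begin{equation}\label{eq:swap}
\E_{I\subseteq_t[n]}\inner{\rho_Iu}{u}=\E_{J\subseteq_{2t}[n]}\norm{\Pi_J(u\otimes f)}_2^2.
\end{equation}
Taking $u=f$ shows that $\bx_t(f)$ is non-increasing for $t\in[0,1/2]$.

\begin{lemma}\label{lem:partial}
Suppose that $0<t\leq1/2$ and $\bx_t(f)\geq\xi>0$. Put $d=\lceil64t^{-2}\xi^{-8}\rceil$. With probability at least $\xi^4/2$ over $B\subseteq_t[n]$, there are unit vectors $\phi=(\phi_i)_{i\notin B}$ such that $\norm{\Gamma_d^\phi f}_2\geq\xi^2/4$.
\end{lemma}
\begin{proof}
Let $M=\E_{B\subseteq_t[n]}\rho_B$, a positive semidefinite contraction on $L_2(\Sigma^n)$. We have $\inner{Mf}{f}\geq\xi$. Cauchy--Schwarz for the form defined by $M$ gives
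\[
\xi^2\leq\norm{Mf}_2^2=\E_B\inner{\rho_Bf}{Mf}\leq\bigl(\E_B\inner{M\rho_Bf}{\rho_Bf}\bigr)^{1/2}.
\]
Apply~\eqref{eq:swap} with $u=\rho_Bf=\rho_{\overline B}f$ and with $J$ independent of $B$. Replacing $J$ by $K=J\cap B$ can only increase the norm, so
\begin{equation}\label{eq:large}
\E_{B,K}\norm{\Pi_K(\rho_{\overline B}f\otimes f)}_2^2\geq\xi^4.
\end{equation}
Note that $K\subseteq B$, and that $K$ is distributed as $K\subseteq_\kappa[n]$ with $\kappa=2t^2$.

For $T\subseteq[n]$, let $m_T$ be the squared norm of the component of $f\otimes f$ on which $S_i$ acts as $-1$ exactly for $i\in T$. Then $\sum_Tm_T\leq1$, and hence
\begin{equation}\label{eq:small}
\E_K\sum_{i\notin K}\norm{\Pi_K(1-\Pi_i)(f\otimes f)}_2^2=\sum_T|T|(1-\kappa)^{|T|}m_T\leq1/\kappa.
\end{equation}

We next decompose $\Pi_K$. Let $w_i$ be a uniformly random unit vector in the complex space $L_2(\Sigma)$. By Schur's lemma, the expected projection onto $w_i\otimes w_i$ is $\binom{|\Sigma|+1}{2}^{-1}\Pi_i$. For independent $w_i$, $i\in K$, define a function of the variables outside $K$ by
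\[
f_w=\E_{x_K}\Bigl[f(x_K,\cdot)\prod_{i\in K}\overline{w_i(x_i)}\Bigr].
\]
Write $\int dw$ for $\binom{|\Sigma|+1}{2}^{|K|}\E_w$. If an operator $X$ acts only on coordinates outside $K$, then
\begin{equation}\label{eq:design}
\norm{\Pi_KX(f\otimes f)}_2^2=\int\norm{X(f_w\otimes f_w)}_2^2\,dw.
\end{equation}
Give the triples $(B,K,w)$ the measure $\Pr[B,K]\,\norm{f_w}_2^4\,dw$. By~\eqref{eq:design} with $X=1$, the triples with a given $B$ have total mass at most $\Pr[B]$. When $f_w\neq0$, put
\[
v=f_w/\norm{f_w}_2,\qquad \mathcal{E}(v)=\sum_{i\notin K}\norm{(1-\Pi_i)(v\otimes v)}_2^2.
\]
By~\eqref{eq:large}--\eqref{eq:design}, the integral of $\norm{\rho_{\overline B}v}_2^2$ is at least $\xi^4$, and the integral of $\mathcal{E}(v)$ is at most $1/\kappa$. Here $\rho_{\overline B}$ is still the operator defined by $f$. Since $\norm{\rho_{\overline B}v}_2\leq1$, Markov's inequality shows that the triples satisfying
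\[
\norm{\rho_{\overline B}v}_2\geq\xi^2/2,\qquad\mathcal{E}(v)\leq2t^{-2}\xi^{-4}
\]
have mass at least $\xi^4/2$. So with probability at least $\xi^4/2$, the set $B$ belongs to such a triple. Fix one.

For $i\notin B$, let $\phi_i$ be a top unit eigenvector of $\sigma_i=\rho_{\{i\}}[v]$. As $\Tr\sigma_i=1$, the largest eigenvalue of $\sigma_i$ is at least $\Tr(\sigma_i^2)$. By~\eqref{eq:rho} applied to $v$,
\[
\inner{N_i^\phi v}{v}=1-\inner{\sigma_i\phi_i}{\phi_i}\leq1-\Tr(\sigma_i^2)=2\norm{(1-\Pi_i)(v\otimes v)}_2^2.
\]
Thus $\inner{N^\phi v}{v}\leq4t^{-2}\xi^{-4}$. Writing $\Gamma=\Gamma_d^\phi$, we get $\norm{v-\Gamma v}_2\leq\xi^2/4$ from~\eqref{eq:markov}, and so $\norm{\rho_{\overline B}\Gamma v}_2\geq\xi^2/4$. Both $\Gamma$ and $\rho_{\overline B}$ are operators on $L_2(\Sigma^{\overline B})$. On that space,
\[
(\xi^2/4)^2\leq\norm{\rho_{\overline B}\Gamma}_{\mathrm{op}}^2\leq\norm{\rho_{\overline B}^{1/2}\Gamma}_{\mathrm{op}}^2\leq\Tr(\Gamma\rho_{\overline B})=\norm{\Gamma f}_2^2.\qedhere
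\]
\end{proof}

In Lemma~\ref{lem:partial}, only the degree depends on $t$. This lets us remove the exceptional set $B$.

\begin{lemma}\label{lem:global}
Suppose that $0<\beta,\xi\leq1/2$ and $\bx_\beta(f)\geq\xi$. Then there are unit vectors $\phi=(\phi_i)_{i\in[n]}$ and a positive integer $D\leq(\beta\xi)^{-O(1)}$ such that $\norm{\Gamma_D^\phi f}_2\geq\xi^8/512$.
\end{lemma}
\begin{proof}
Put $\gamma=\xi^2/4$, $r=\lceil\max(\beta^{-1},4\xi^{-4}\gamma^{-2})\rceil$ and $t=1/r$. Then $\bx_t(f)\geq\xi$. Let $d$ be as in Lemma~\ref{lem:partial}.

Assign each coordinate independently and uniformly to one of $r$ parts. Each part is distributed as $B\subseteq_t[n]$. So for some assignment, at least $r\xi^4/2\geq2\gamma^{-2}$ parts satisfy the conclusion of Lemma~\ref{lem:partial}. Call them $B_1,\ldots,B_k$, with vectors $\phi^1,\ldots,\phi^k$ and projections $\Gamma^{(1)},\ldots,\Gamma^{(k)}$.

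The unit vectors $g_j=\Gamma^{(j)}f/\norm{\Gamma^{(j)}f}_2$ satisfy $\inner{f}{g_j}\geq\gamma$. Hence
\[
\sum_{j\neq j'}\Real\inner{g_j}{g_{j'}}=\Bigl\|\sum_jg_j\Bigr\|_2^2-k\geq k^2\gamma^2-k\geq k^2\gamma^2/2.
\]
After relabelling, $|\inner{g_1}{g_2}|\geq\gamma^2/2$. Then $g=\Gamma^{(1)}\Gamma^{(2)}f$ has norm at most $1$, and
\[
|\inner fg|=|\inner{\Gamma^{(1)}f}{\Gamma^{(2)}f}|\geq\gamma^4/2=\xi^8/512.
\]
Set $\phi_i=\phi_i^1$ for $i\notin B_1$ and $\phi_i=\phi_i^2$ for $i\in B_1$; this is possible because $B_1\cap B_2=\emptyset$. The function $g$ lies in the spectral subspace $[0,d]$ of $\sum_{i\notin B_1}N_i^\phi$. It also lies in the spectral subspace $[0,d]$ of $\sum_{i\in B_1}N_i^\phi$, since $\Gamma^{(2)}f$ does and $\Gamma^{(1)}$ does not act on $B_1$. These two sums commute, so $\Gamma_{2d}^\phi g=g$. Take $D=2d$.
\end{proof}

\subsection{From Product Vectors to Product Functions}
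The vectors $\phi_i$ need not have modulus $1$. We use the boundedness of $f$ to correct this.

\begin{lemma}\label{lem:unimodular}
Let $f$ be $1$-bounded, and let $\phi=(\phi_i)_{i\in[n]}$ be unit vectors with $\norm{\Gamma_d^\phi f}_2\geq\gamma>0$, where $d\geq1$. Then there are a product function $P$ and $d'=O(d/\gamma^4)$ such that $\norm{\Gamma_{d'}^Pf}_2\geq\gamma/2$.
\end{lemma}
\begin{proof}
Let $g=\Gamma_d^\phi f/\norm{\Gamma_d^\phi f}_2$, so that $\inner fg\geq\gamma$. Put $P_i=\phi_i/|\phi_i|$, with value $1$ where $\phi_i$ vanishes. Let $a_i=|\phi_i|^2-1$ and $\sigma^2=\sum_i\norm{a_i}_2^2$. Then $\E[a_i]=0$ and $\norm{\phi_i-P_i}_2\leq\norm{a_i}_2$. We first bound $\sigma$.

Let $Y_i$ be multiplication by $a_i(x_i)-\norm{a_i}_2^2$. Since $\norm{a_i}_2^2=\inner{a_i\phi_i}{\phi_i}$, we have $\inner{Y_i\phi_i}{\phi_i}=0$ and $\norm{Y_i}_{\mathrm{op}}\leq2\norm{a_i}_\infty=O(\norm{a_i}_2)$. The first of these facts gives
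\[
Y_i=N_i^\phi Y_i+(1-N_i^\phi)Y_iN_i^\phi.
\]
As $Y_i$ acts on one coordinate, $Y_ig$ lies in the image of $\Gamma_{d+1}^\phi$. With $u=\Gamma_{d+1}^\phi f$, Cauchy--Schwarz therefore gives
\[
\Bigl|\sum_i\inner{f}{Y_ig}\Bigr|=\Bigl|\sum_i\inner{u}{Y_ig}\Bigr|
\leq\sum_i\norm{Y_i}_{\mathrm{op}}\bigl(\norm{N_i^\phi u}_2+\norm{N_i^\phi g}_2\bigr)=O(\sigma\sqrt d).
\]
On the other hand, $\sum_iY_i$ is multiplication by $a-\sigma^2$, where $a(x)=\sum_ia_i(x_i)$ has $2$-norm $\sigma$. Since $f$ is $1$-bounded, $|\inner{f}{ag}|\leq\sigma$. Hence $\gamma\sigma^2\leq\sigma+O(\sigma\sqrt d)$, and so $\sigma^2=O(d/\gamma^2)$.

Now $\norm{N_i^P-N_i^\phi}_{\mathrm{op}}\leq2\norm{a_i}_2$, so
\[
\sum_i\norm{N_i^Pg}_2^2\leq2d+8\sigma^2=O(d/\gamma^2).
\]
By~\eqref{eq:markov}, $\norm{g-\Gamma_{d'}^Pg}_2\leq\gamma/2$ for some $d'=O(d/\gamma^4)$. Thus $\norm{\Gamma_{d'}^Pf}_2\geq|\inner{f}{\Gamma_{d'}^Pg}|\geq\gamma/2$.
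\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Lemmas~\ref{lem:box}, \ref{lem:global} and~\ref{lem:unimodular}, applied in this order, give a product function $P$ and $d'\leq\eps^{-O(1)}$ with $\norm{\Gamma_{d'}^Pf}_2\geq\eps^{O(1)}$. Write $\Gamma_{d'}^Pf/\norm{\Gamma_{d'}^Pf}_2=PL$. Then $L$ is as required.
\end{proof}

\section{Density Increment Tools}
From now on $\mu$ is the law of $(x,x+a,x+2a)$ for independent uniform $x\in\F_p$ and $a\in\{0,1\}$, and implied constants depend only on $p$. The marginals of $\mu$ are uniform. It is pairwise connected, because each of $1$ and $2$ generates the additive group of $\F_p$. Write
\[
\Lambda(f,g,h)=\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)],\qquad\Lambda(f)=\Lambda(f,f,f).
\]

\subsection{Approximating Dual Functions}
A \emph{dual function} is a function $x\mapsto\E[g(y)h(z)\mid x]$ with $g,h\colon\F_p^n\to[-1,1]$, or the analogous function for either of the other two positions. Let $\mathcal D$ be the convex hull of the dual functions. It is a compact symmetric set of $[-1,1]$-valued functions, and it contains the constant $1$. For real $u$, put $\norm u_\Lambda=\max_{D\in\mathcal D}\inner uD$. If $u$ and $u'$ take values in $[-K,K]$, then changing one argument at a time gives
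\begin{equation}\label{eq:telescope}
|\Lambda(u)-\Lambda(u')|\leq3K^2\norm{u-u'}_\Lambda.
\end{equation}

\begin{lemma}\label{lem:dual}
There is an integer $C_1=C_1(p)\geq1$ with the following property. For all $D\in\mathcal D$ and $0<\delta\leq1/2$, there are $R\leq\delta^{-C_1}$ product functions $P_k$, and functions $L_k$ of degree at most $\delta^{-C_1}$ with $\norm{L_k}_2\leq1$, such that
\[
\Bigl\|D-\Real\sum_{k=1}^RP_kL_k\Bigr\|_1\leq\delta.
\]
\end{lemma}
\begin{proof}
Let $C$ be a constant for which Theorem~\ref{thm:inverse} holds in all three positions, and put $\gamma=(\delta/2)^C$. Let $\mathcal K$ be the convex hull of the functions $\gamma^{-1}\Real(PL)$, where $P$ is a product function, $\deg L\leq1/\gamma$ and $\norm L_2\leq1$.

Consider any $u\colon\F_p^n\to[-1,1]$. If $\inner uD>\delta/2$, then Theorem~\ref{thm:inverse} gives $s\in\mathcal K$ with $\inner us\geq1\geq\inner uD$. Otherwise take $s=0$. In both cases $\inner{u}{D-s}\leq\delta/2$. By the minimax theorem a single $s\in\mathcal K$ works for all $u$, which means that $\norm{D-s}_1\leq\delta/2$.

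We finish with Maurey's sampling argument. Write $s$ as the expectation of a random function $\gamma^{-1}\Real(PL)$, and average $R=\lceil4\gamma^{-2}\delta^{-2}\rceil$ independent samples. The expected squared $2$-norm of the error is at most $\gamma^{-2}/R\leq\delta^2/4$. Fix an outcome with error at most $\delta/2$, and absorb the factor $1/(\gamma R)\leq1$ into each $L$.
\end{proof}

\subsection{Making Product Functions Nearly Constant}
Fix product functions $P_k(x)=\prod_iP_{k,i}(x_i)$, $1\leq k\leq R$, on $\F_p^N$. Call a block subspace $W\subseteq\F_p^N$ \emph{flat} if $|P_k(x)-P_k(x')|\leq1/N$ for all $k$ and all $x,x'\in W$.

\begin{lemma}\label{lem:flat}
There are $C_0$ and $N_0$, depending only on $p$, such that the following holds when $N\geq N_0$, $0<\eta\leq1$ and $R/\eta\leq N^{1/20}$. There is a random block subspace $W\subseteq\F_p^N$ such that:
\begin{enumerate}
\item $\dim W\geq\eta N/(C_0R^{16})$ always;
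\item $W$ is flat with probability at least $1-\eta$;
\item if we sample $W$ and then a uniform $x\in W$, the law of $x$ is within $\ell_1$-distance $1/N$ of uniform.
\end{enumerate}
\end{lemma}

The key point is that the relative dimension $\eta/(C_0R^{16})$ does not depend on $N$. We first show how to create a single block.

\begin{claim}\label{claim:block}
Let $N$ be sufficiently large in terms of $p$, and let $R\leq N^{1/20}$. Let $U\subseteq[N]$ have size at least $N/2$, and let $\psi\colon\F_p^U\to[-N,N]$. Suppose that no fixing of at most $16$ coordinates raises the mean of $\psi$ by $128/N$ or more. Then there are a non-empty $I\subseteq U$ with $|I|\leq12p^2R$, and $z\in\F_p^I$, such that:
\begin{enumerate}
\item for each $k$, the numbers $\prod_{i\in I}P_{k,i}(z_i+s)$, $s\in\F_p$, are within $4\pi p/N^3$ of each other;
\item $\E[\psi\mid x_I=y]\geq\E[\psi]-O(R^{16}/N)$ for every $y\in\F_p^I$.
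\end{enumerate}
\end{claim}
\begin{proof}
Put $b=12pR$. For $T\subseteq U$, $k\leq R$ and $u\in\F_p$, let $\Theta_T(k,u)=\prod_{i\in T}P_{k,i}(u)$. Divide the unit circle into $N^3$ equal arcs, and classify the $b$-element subsets of $U$ by the arcs containing these $pR$ numbers. Since $2b\leq N^{1/8}$, some class $\mathcal F$ has size
\[
|\mathcal F|\geq(N/2b)^bN^{-3pR}\geq N^{5b/8}.
\]
For $Z\subseteq U$, let $\mathcal F_Z=\{T\setminus Z:Z\subseteq T\in\mathcal F\}$. Choose an inclusion-maximal $Z$ with $|\mathcal F_Z|\geq N^{-|Z|/2}|\mathcal F|$. Then $|Z|<b$, because $|\mathcal F|>N^{b/2}$. So the members of $\mathcal F_Z$ are non-empty. By maximality, a uniform $T\in\mathcal F_Z$ satisfies
\[
\Pr[S\subseteq T]\leq N^{-|S|/2}\qquad\text{for all }S\subseteq U.
\]
Also $\Theta_{T\cup Z}=\Theta_T\Theta_Z$, so $\norm{\Theta_T-\Theta_{T'}}_\infty\leq2\pi/N^3$ for all $T,T'\in\mathcal F_Z$.

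Sample $T_u\in\mathcal F_Z$ independently and uniformly for $u\in\F_p$, and let $I=\bigcup_uT_u$. The sets $T_u$ are pairwise disjoint with probability at least $1-p^2bN^{-1/2}\geq3/4$. A union bound gives $\Pr[S\subseteq I]\leq(pN^{-1/2})^{|S|}$. Moreover $\sum_{|S|=r}\Pr[S\subseteq I]\leq(pb)^r$, and $\norm{\psi^{=S}}_\infty\leq p^{|S|/2}\norm{\psi^{=S}}_2$. By Cauchy--Schwarz,
\begin{align*}
\E\sum_{S\subseteq I,\,|S|=r}\norm{\psi^{=S}}_\infty
&\leq p^{r/2}\norm\psi_2\Bigl(\sum_{|S|=r}\Pr[S\subseteq I]^2\Bigr)^{1/2}\\
&\leq N\bigl(p^3bN^{-1/2}\bigr)^{r/2}\leq N^{1-r/8}.
\end{align*}
The sum of these bounds over $r\geq17$ is at most $1/N$. By Markov's inequality we may fix pairwise disjoint sets $T_u$ for which
\begin{equation}\label{eq:high}
\sum_{S\subseteq I,\,|S|\geq17}\norm{\psi^{=S}}_\infty\leq2/N.
\end{equation}

A set of at most $16$ coordinates has at most $p^{16}$ fixings, and the resulting changes in the mean of $\psi$ sum to zero. By hypothesis, each change is therefore $O(1/N)$ in absolute value. By~\eqref{eq:ES}, $\norm{\psi^{=S}}_\infty=O(1/N)$ whenever $1\leq|S|\leq16$. There are $O(R^{16})$ such subsets of $I$. Together with~\eqref{eq:high} and~\eqref{eq:ES}, this proves the second item.

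For the first item, put $z_i=u$ for $i\in T_u$. Then
\[
\prod_{i\in I}P_{k,i}(z_i+s)=\prod_{u\in\F_p}\Theta_{T_u}(k,u+s).
\]
This is within $2\pi p/N^3$ of $\prod_{u}\Theta_{T_0}(k,u+s)$, which does not depend on $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Put $m=\lceil\eta N/(C_0R^{16})\rceil$. We choose $C_0$ large and then $N_0$ large. As $\eta N/R^{16}\geq N^{1/5}$, we have $m\leq2\eta N/(C_0R^{16})$.

We will show that for every $\psi\colon\F_p^N\to[-N,N]$ there is a block subspace $W$ of dimension at least $m$ with
\begin{equation}\label{eq:game}
\E_{x\in W}[\psi(x)]-\E[\psi]-1_{W\text{ is not flat}}\geq-\eta.
\end{equation}
This suffices. Indeed, the minimax theorem then gives a distribution on such subspaces for which~\eqref{eq:game} holds in expectation for every $\psi$. Let $\Delta$ be the $\ell_1$-distance in the third item. Minimizing over $\psi$ gives $N\Delta+\Pr[W\text{ is not flat}]\leq\eta$, and the lemma follows.

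We construct $W$ greedily, starting from $\F_p^N$. At each stage a coordinate is fixed, or lies in a finished block, or is free. Free coordinates count as singleton blocks of the current subspace. Let $U$ be the set of free coordinates, and let $\psi_U(x_U)$ be the average of $\psi$ on the current subspace given $x_U$. We make one of two moves.
\begin{enumerate}
\item[(a)] If fixing at most $16$ free coordinates raises the average by at least $128/N$, we fix them.
\item[(b)] Otherwise we apply Claim~\ref{claim:block} to $\psi_U$. We make $I$ a finished block by requiring $x_I\in\{z+s1_I:s\in\F_p\}$. The average falls by at most $O(R^{16}/N)$.
\end{enumerate}
Stop as soon as there have been $\lceil N/128\rceil$ moves of type (a) or $m$ moves of type (b). The moves use at most $16\lceil N/128\rceil+12p^2Rm\leq N/2$ coordinates. Hence $|U|\geq N/2$ throughout, and the claim applies. The total loss in moves of type (b) is $O(mR^{16}/N)\leq\eta$, by the choice of $C_0$.

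If we stopped because of type (a), the average has risen by at least $1-\eta$. The current subspace has dimension at least $N/2\geq m$, and it satisfies~\eqref{eq:game} whether or not it is flat.

If we stopped because of type (b), fix all remaining free coordinates so that the average does not fall. The resulting subspace has dimension $m$. On it each $P_k$ varies by at most $4\pi pm/N^3\leq1/N$. It is therefore flat, and~\eqref{eq:game} holds.
\end{proof}

\section{Proof of the Main Result}
\begin{definition}
A function $F\colon\F_p^n\to[0,\infty)$ is \emph{$c$-spread} if $\E[F]=1$ and every block subspace $W$ satisfies
\[
\E_{x\in W}[F(x)]\leq(n/\dim W)^c.
\]
\end{definition}
Every point lies in a block subspace of dimension $1$, so a $c$-spread function satisfies $\norm F_\infty\leq pn^c$. In this section, implied constants do not depend on $c$.

\subsection{Bounded Models for Spread Functions}
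\begin{lemma}\label{lem:model}
There are $C_2\geq1$ and $0<c_0\leq1/(8C_2)$, depending only on $p$, with the following property. Let $0<c\leq c_0$, let $n$ be sufficiently large in terms of $p$ and $c$, and put
\[
J=\lceil8c\log_2n\rceil,\qquad K_j=2^{C_2cj}.
\]
If $F\colon\F_p^n\to[0,\infty)$ is $c$-spread, then for each $1\leq j\leq J$ there is $F_j\colon\F_p^n\to[0,K_j]$ with $\norm{F-F_j}_\Lambda=O(2^{-j/2})$.
\end{lemma}
\begin{proof}
For $D\in\mathcal D$ write $D_+=\max(D,0)$. By the minimax theorem,
\[
\min_{0\leq G\leq K_j}\norm{F-G}_\Lambda=\max_{D\in\mathcal D}\bigl(\inner FD-K_j\E[D_+]\bigr).
\]
Fix $D\in\mathcal D$ and put $v=D_+$. Since $F\geq0$, it suffices to prove
\begin{equation}\label{eq:goal}
\inner Fv\leq K_j\E[v]+O(2^{-j/2}).
\end{equation}
We do this by building nested random block subspaces on which $v$ is closer and closer to constant.

\paragraph{Removing the low-degree parts.}
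For $j\leq\ell\leq J$, apply Lemma~\ref{lem:dual} with $\delta=2^{-\ell}$, and call the resulting functions $P_{\ell,k}$ and $L_{\ell,k}$. By~\eqref{eq:inf},
\[
\sum_{i=1}^n\sum_{\ell=j}^J2^{-3C_1\ell}\sum_k\Inf_i[L_{\ell,k}]\leq\sum_{\ell\geq1}2^{-C_1\ell}\leq1.
\]
So at least $n/2$ coordinates $i$ satisfy $\sum_k\Inf_i[L_{\ell,k}]\leq2^{3C_1\ell+1}/n$ for all $\ell$. Among these coordinates choose disjoint sets $I_j,\ldots,I_J$ with
\[
|I_\ell|=\lfloor2^{-(4C_1+2)\ell}n\rfloor.
\]
Let $U_\ell=I_\ell\cup\cdots\cup I_J$, so that $|U_\ell|\leq2^{1-(4C_1+2)\ell}n$. Define
\[
L'_{\ell,k}=\E[L_{\ell,k}\mid x_{\overline{U_\ell}}],\qquad s_\ell=\Real\sum_kP_{\ell,k}L'_{\ell,k}.
\]
By Cauchy--Schwarz and~\eqref{eq:inf},
\[
\sum_k\norm{L_{\ell,k}-L'_{\ell,k}}_2\leq\bigl(2^{C_1\ell}\,|U_\ell|\,2^{3C_1\ell+1}/n\bigr)^{1/2}\leq2\cdot2^{-\ell}.
\]
Hence $\norm{D-s_\ell}_1\leq3\cdot2^{-\ell}$.

\paragraph{Flattening the product functions.}
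Put $\zeta=J/\sqrt n$, and recall that $2^J\leq2n^{8c}$. If $c_0$ is small in terms of $C_1$ and $n$ is large, then
\[
|I_J|\geq\sqrt n\geq N_0,\qquad2^{(C_1+1)J+1}\leq n^{1/40},\qquad\zeta\leq2^{-(C_1+2)J}.
\]
For each $j\leq r\leq J$, consider the factors on $I_r$ of all the $P_{\ell,k}$ with $\ell\leq r$. These are at most $2^{C_1r+1}$ product functions on $\F_p^{I_r}$. Apply Lemma~\ref{lem:flat} to them with $\eta=2^{-r}$, independently for each $r$. We obtain random block subspaces $W_r\subseteq\F_p^{I_r}$ with
\[
\dim W_r\geq\frac{2^{-r}|I_r|}{C_0\,2^{16(C_1r+1)}}\geq2^{-C_2r}n
\]
for a constant $C_2=C_2(p)\geq1$. This defines $C_2$, and we decrease $c_0$ so that $c_0\leq1/(8C_2)$.

Given these subspaces, sample $X\in\F_p^n$ by choosing each $X_{I_r}$ uniformly in $W_r$ and all other coordinates uniformly, independently of each other. The law of $X$ is within $\ell_1$-distance $\sum_r1/|I_r|\leq\zeta$ of uniform. Thus every function $\varphi$ satisfies
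\begin{equation}\label{eq:close}
\bigl|\E[\varphi(X)]-\E[\varphi]\bigr|\leq\zeta\norm\varphi_\infty.
\end{equation}

Let $\mathcal G_\ell$ be the $\sigma$-algebra generated by $W_j,\ldots,W_J$ and $X_{\overline{U_\ell}}$. It increases with $\ell$. Given $\mathcal G_\ell$, the point $X$ is uniform on $\{X_{\overline{U_\ell}}\}\times W_\ell\times\cdots\times W_J$. This is a block subspace of dimension at least $2^{-C_2\ell}n$. Since $F$ is $c$-spread,
\begin{equation}\label{eq:spread}
\E[F(X)\mid\mathcal G_\ell]\leq K_\ell.
\end{equation}

Put $v_\ell=\E[v(X)\mid\mathcal G_\ell]$. We claim that
\begin{equation}\label{eq:const}
\E|v(X)-v_\ell|=O(2^{-\ell}).
\end{equation}
Let $X'$ be a conditionally independent copy of $X$ given $\mathcal G_\ell$. By Jensen's inequality it is enough to bound $\E|v(X)-v(X')|$. With probability at least $1-2^{1-\ell}$, all of $W_\ell,\ldots,W_J$ are flat. In that case $|P_{\ell,k}(X)-P_{\ell,k}(X')|\leq\zeta$ for every $k$, while $L'_{\ell,k}(X)=L'_{\ell,k}(X')$ always. Hence, in that case,
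\[
|v(X)-v(X')|\leq e(X)+e(X')+e'(X),
\]
where $e=\min(1,|D-s_\ell|)$ and $e'=\min(1,\zeta\sum_k|L'_{\ell,k}|)$. Under the uniform measure, $\E[e]\leq3\cdot2^{-\ell}$ and $\E[e']\leq\zeta2^{C_1\ell}\leq2^{-\ell}$. Since $X'$ has the same law as $X$, \eqref{eq:close} gives~\eqref{eq:const}.

\paragraph{Summing over the scales.}
Write
\[
v(X)=v_j+\sum_{\ell=j}^{J-1}(v_{\ell+1}-v_\ell)+(v(X)-v_J),
\]
multiply by $F(X)$ and take expectations. The variable $v_j$ is non-negative and $\mathcal G_j$-measurable, and $|v_{\ell+1}-v_\ell|$ is $\mathcal G_{\ell+1}$-measurable. So~\eqref{eq:spread} and~\eqref{eq:const} give
\[
\E[F(X)v(X)]\leq K_j\E[v(X)]+O\Bigl(\sum_{\ell=j}^{J-1}K_{\ell+1}2^{-\ell}+\norm F_\infty2^{-J}\Bigr).
\]
We have $K_\ell\leq2^{\ell/8}$ and $\norm F_\infty\leq pn^c\leq p2^{J/8}$, so the error term is $O(2^{-j/2})$. By~\eqref{eq:close}, replacing $X$ by a uniform point costs at most $\zeta(\norm F_\infty+K_j)=O(2^{-J})$. This proves~\eqref{eq:goal}.
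\end{proof}

\subsection{Counting Progressions in Spread Functions}
\begin{lemma}\label{lem:count}
There are $c>0$ and $n_0$, depending only on $p$, such that if $n\geq n_0$, then every $c$-spread function $F$ on $\F_p^n$ satisfies $\Lambda(F)\geq0.9$.
\end{lemma}
\begin{proof}
Let $c\leq c_0$, and let $F_1,\ldots,F_J$ be given by Lemma~\ref{lem:model}. Recall that $K_\ell\leq2^{\ell/8}$ and $\norm F_\infty\leq p2^{J/8}$. By~\eqref{eq:telescope},
\[
|\Lambda(F_{\ell+1})-\Lambda(F_\ell)|=O(2^{-\ell/4}),\qquad|\Lambda(F)-\Lambda(F_J)|=O(2^{-J/4}).
\]
Also $|\E[F_j]-1|\leq\norm{F-F_j}_\Lambda$. So there is $C_3=C_3(p)$, independent of $c$, such that for all $1\leq j\leq J$,
\[
|\Lambda(F)-\Lambda(F_j)|\leq C_32^{-j/4},\qquad|\E[F_j]-1|\leq C_32^{-j/4}.
\]
First choose $j\geq1$ with $C_32^{-j/4}\leq0.01$. Next choose $0<c\leq c_0$ with $K_j\leq1.01$. Finally, choose $n_0$ so that for $n\geq n_0$ Lemma~\ref{lem:model} applies and $J\geq j$.

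The function $G=F_j/1.01$ takes values in $[0,1]$ and has mean at least $0.98$. Since $u_1u_2u_3\geq u_1+u_2+u_3-2$ on $[0,1]^3$, we get $\Lambda(F_j)\geq\Lambda(G)\geq0.94$. Hence $\Lambda(F)\geq0.93$.
\end{proof}

\subsection{Concluding the Argument}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ and $n_0$ be as in Lemma~\ref{lem:count}. Let $A\subseteq\F_p^n$ have density $\alpha>0$ and contain no restricted $3$-AP. Write $\alpha_W$ for the density of $A$ in a block subspace $W$. Choose $W$ to maximize $\alpha_W(\dim W)^c$, and put $m=\dim W$. Comparing $W$ with $\F_p^n$ gives
\begin{equation}\label{eq:final}
\alpha n^c\leq\alpha_Wm^c\leq m^c.
\end{equation}

Identify $W$ with $\F_p^m$, and let $F=1_{A\cap W}/\alpha_W$. By Fact~\ref{fact:block} and the choice of $W$, the function $F$ is $c$-spread. By the same fact, only the difference $a=0$ contributes to $\Lambda(F)$. Therefore
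\[
\Lambda(F)=2^{-m}\E[F^3]\leq2^{-m}\norm F_\infty^2\leq2^{-m}p^2m^{2c}.
\]
For large $m$ this contradicts Lemma~\ref{lem:count}, so $m\leq m_0$ for some $m_0=m_0(p)$. Now~\eqref{eq:final} gives $\alpha\leq m_0^c\,n^{-c}$.
\end{proof}

\end{document}
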